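\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{mainthm}{Theorem~\ref{thm:main}}
\newtheorem*{maincor}{Corollary~\ref{cor:words}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{problem}[equation]{Problem}
\newtheorem{remark}[equation]{Remark}
\newcommand{\T}{\mathcal{T}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Mod}{\operatorname{Mod}^+}
\newcommand{\wt}{\widetilde}

\title{Deciding reducibility of mapping classes in quasi-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $O(\ell\log^2\ell)$ bit operations suffice to decide whether a mapping class of length $\ell$ is reducible, and to find its Nielsen--Thurston type and canonical curve system. The surface may be closed or marked, and the implied constant is polynomial in its complexity.

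We first solve these problems with linearly many additions, subtractions and comparisons of long integers, by combing a triangulation along the image of an arc. We then show that any $t$ such operations on a fixed number of registers can be simulated in time $O(t\log^2 t)$. This also removes a logarithmic factor from the best known bound for the word problem.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020):} 57K20, 20F10, 68W40

\section{Introduction}

Let $S$ be a connected, oriented surface with a finite, possibly empty, set $V$ of marked points such that $\chi(S-V)<0$. Write $\zeta$ for the number of edges in a triangulation of $S$ with vertex set $V$, or with a single vertex if $V$ is empty. The edges of our triangulations are ordered and oriented. Following Bell \cite{Bell}, we specify a mapping class $h\in\Mod(S)$ by a triangulation $\T$ and a \emph{path} of flips and relabellings from $\T$ to $h(\T)$. A word in a fixed generating set gives a path of proportional length.

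\begin{definition}
A mapping class is \emph{reducible} if it preserves a non-empty multicurve. A curve is \emph{periodic} if its orbit under $h$ is finite. The \emph{canonical curve system} $\sigma(h)$ consists of the periodic curves that cross no periodic curve.
\end{definition}

\begin{problem}
Given a path representing $h$, decide whether $h$ is reducible and find $\sigma(h)$.
\end{problem}

For a fixed marked surface, Bell showed that reducibility is in $\mathbf{NP}$ \cite{Bell}; see also Koberda and Mangahas \cite{KM}. Bell and Webb then computed the Nielsen--Thurston type and $\sigma(h)$ in polynomial time for a fixed surface, and they report independent work of Margalit, Strenner and Yurtta\c{s} \cite{BW}. Baroni computed the type in time polynomial in both the length and $\zeta$ \cite{Baroni}. Quadratic time is known for the type of a braid of fixed index \cite{Calvez}, and for the stretch factor of a class known to be pseudo-Anosov \cite{MSTY}. We know of no earlier subquadratic algorithm for reducibility on a general surface. We prove:

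\begin{mainthm}
There is a deterministic algorithm which, given a path of length $\ell\ge2$ representing $h\in\Mod(S)$, decides whether $h$ is reducible, finds its Nielsen--Thurston type and computes $\sigma(h)$. It runs in time $\poly(\zeta)\,\ell\log^2\ell$.
\end{mainthm}

In Section~\ref{sec:machines} we show that $t$ additions, subtractions and comparisons in $d$ registers can be simulated in time $\poly(d)\,t\log^2t$. This generalises the half-GCD algorithm \cite{Schonhage}, which Bell and Schleimer adapted to curves in order to solve the word problem in time $O(\ell\log^3\ell)$ \cite{BS}. Our use of small linear forms is related to the preprocessing of Frank and Tardos \cite{FT}, but needs no lattice reduction.

In Section~\ref{sec:triangulations} we study the combing of a triangulation along an arc. This construction is due to Hatcher and Mosher \cite{Hatcher,Mosher}, and our analysis of its spirals follows ideas of \cite{AHT,EN}. In Section~\ref{sec:subsurfaces} we show that the combing has linear length, and that every subsurface with a large projection can be read off from one of its triangulations. In Section~\ref{sec:reducibility} we apply this to the images of the edges of $\T$ under powers of $h$. The idea of searching between a curve and its image under a large power is that of \cite{BW}. Finally, in Section~\ref{sec:closed}, we treat closed surfaces and deduce that:

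\begin{maincor}
For a fixed surface and a fixed finite generating set, the reducibility problem and the word problem for $\Mod(S)$ can be solved in time $O(\ell\log^2\ell)$, where $\ell$ is the word length.
\end{maincor}

We do not reach linear time; see Remark~\ref{rem:limits}.

\subsection{Notation}

Curves and arcs are simple, essential and considered up to isotopy, and arcs end at marked points. We say that $x$ and $y$ \emph{cross} if their geometric intersection number $\iota(x,y)$ is positive. Logarithms are to base two. The constants in $O(\cdot)$, the constants called $C$ and the polynomials $\poly(\cdot)$ are all independent of $S$.

\subsection{Model of computation}

Time is measured on a multitape Turing machine. Integers with $n$ bits can be multiplied and divided in time $O(n\log n)$ \cite{HH}.

A curve or graph is \emph{short} in a triangulation if it has size $\poly(\zeta)$ and meets the edges $\poly(\zeta)$ times. Short objects are drawn explicitly. We can therefore cut along them, take regular neighbourhoods and remove bigons in time $\poly(\zeta)$, and we do so without comment.

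\section{Additive machines}\label{sec:machines}

\begin{definition}
An \emph{additive machine} consists of $d$ integer registers $x[1],\dots,x[d]$ and a Turing machine, the \emph{controller}, which cannot read them. In one \emph{operation} the controller asks for the sign of a register, or performs an assignment $x[i]\leftarrow x[j]$ or $x[i]\leftarrow x[i]\pm x[j]$.
\end{definition}

The leading bits of the registers do not determine a sign when there is cancellation. The next lemma limits how often a new cancellation can be discovered.

\begin{lemma}\label{lem:forms}
Suppose that $ds\ge2$, that $x\in\mathbb{Z}^d$ and that $L_0,\dots,L_d\in\mathbb{Z}^d$ are row vectors with $\|L_i\|_1\le2^s$. Then it is impossible that $0<|L_{i+1}x|\le2^{-2ds}|L_ix|$ for every $i<d$.
\end{lemma}

\begin{proof}
There is a non-trivial relation $\sum a_iL_i=0$ whose non-zero coefficients are minors, up to sign. By Hadamard's inequality $|a_i|\le2^{ds}$. If $a_j$ is the first non-zero coefficient then the inequalities would give
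\[ |L_jx|\le2^{ds}\sum_{i>j}|L_ix|\le2^{1-ds}|L_jx|<|L_jx|. \qedhere\]
\end{proof}

\begin{theorem}\label{thm:simulate}
Suppose that an additive machine starts with $d$ integers of at most $t$ bits and halts within $t$ operations, and that its controller uses time $c$. Given $t\ge2$, its final state, including the registers, can be computed in time $O(c)+\poly(d)\,t\log^2t$.
\end{theorem}

\begin{proof}
We may assume that $t$ is a power of two. Bisect the sequence of operations repeatedly to obtain a binary tree of \emph{blocks}. Let $x_I$ be the vector of registers at the start of a block $I$. If $I$ has length $s$ then it acts on $x_I$ by an integer matrix whose rows have $1$--norm at most $2^s$. When $I$ ends we compute this matrix from those of its two halves.

A \emph{$p$--approximation} is a floating-point number with $O(p)$ significant bits and relative error at most $2^{-p}$. In particular it has the correct sign. A block $I$ of length $s\ge2$ answers \emph{requests} from its halves: given an integer row vector $L$ with $\|L\|_1\le2^s$, it returns an $8ds$--approximation of $Lx_I$. A request from the second half is put in this form using the matrix of the first half. In turn $I$ may request $16ds$--approximations from its parent. The requests of the top block are answered exactly from the input. A block of length one makes a request only if its operation asks for a sign.

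We claim that $I$ need make at most $d+d^2$ requests, however many it receives. Let $p=16ds$. The block stores a basis $L_1,\dots,L_d$ of $\mathbb{Q}^d$, made of integer vectors of norm at most $2^s$, and $p$--approximations of the numbers $y_i=L_ix_I$. It begins with the standard basis, at a cost of $d$ requests.

When asked for $y=Lx_I$, it solves $L=\sum c_iL_i$. By Cramer's rule $|c_i|\le2^{ds}$. It approximates each $c_iy_i$ with relative error at most $2^{2-p}$. Let $\mu$ be the largest absolute value of these approximations, attained at the index $j$. If $\mu=0$ then $y=0$. Otherwise it adds them to obtain $\hat y$ with $|\hat y-y|\le d\,2^{3-p}\mu$.
\begin{itemize}
\item If $|\hat y|\ge2^{-p/4}\mu$ then $\hat y$ is a $p/2$--approximation of $y$, and is returned.
\item Otherwise $|y|\le2^{2-p/4}\,2^{ds}|y_j|\le2^{-2ds}|y_j|$. The block requests $y$ from its parent, returns the answer, and replaces $L_j$ by $L$. This is again a basis as $c_j\ne0$.
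\end{itemize}
A basis vector with $y_j=0$ is never replaced. So, by Lemma~\ref{lem:forms}, each of the $d$ positions is replaced at most $d$ times. This proves the claim.

Hence every block receives $O(d^2)$ requests. Each takes $\poly(d)$ arithmetic operations on integers with $\poly(d)\,s$ bits and on exponents with $O(\log(dt))$ bits. So a block of length $s$ costs $\poly(d)(s\log s+\log t)$. We store the records of the active blocks side by side in order of length. Requests pass only between adjacent records, so this bound includes the head movement. Summing over all blocks gives $\poly(d)\,t\log^2t$. Finally we apply the matrix of the top block to the input.
\end{proof}

All our machines will have $\poly(\zeta)$ registers, one of which holds $1$, and their controllers will use amortised time $\poly(\zeta)$ per operation. So from now on we only count operations.

\section{Triangulations}\label{sec:triangulations}

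Until Section~\ref{sec:closed} we assume that $V\ne\emptyset$. We give $S-V$ a complete hyperbolic metric of finite area and realise curves and arcs as geodesics. Tildes denote lifts to the universal cover.

\subsection{Coordinates}

A triangulation cuts a curve or arc into segments. Each segment turns about a corner of a triangle or runs from a corner to the opposite side. The \emph{coordinates} of the curve or arc are the numbers of segments of each kind. For an arc we also record which end segment comes first, or which edge it is equal to. To update the coordinates after a flip we match three bundles of segments on one side of the flipped edge with three on the other. This takes $O(1)$ operations.

Each non-trivial deck transformation $g$ has an axis in the tree dual to $\wt\T$. The triangles along this axis form the \emph{strip} of $g$, and the edges between them are its \emph{rungs}. If $g$ corresponds to a curve $\omega$ then it shifts the rungs by $\iota(\omega,\T)$.

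\begin{lemma}\label{lem:strip}
Suppose that a lift $\wt x$ of a curve or arc crosses rungs $E$ and $gE$ of the strip of $g$. Then $g$ is hyperbolic and $\wt x$ equals or crosses its geodesic axis.
\end{lemma}

\begin{proof}
Otherwise the endpoints of $\wt x$ lie in one interval of the circle at infinity on which $g$ acts as a translation, and are more than one period apart. Then $\wt x$ crosses $g\wt x$, but $x$ is simple.
\end{proof}

\begin{lemma}\label{lem:intersection}
If $\omega$ is a short curve and $x$ is a curve or arc given by its coordinates, then $\iota(\omega,x)$ can be computed in $\poly(\zeta)$ operations.
\end{lemma}

\begin{proof}
We may assume that $x$ is neither $\omega$ nor an edge. The lifts of $x$ meet the strip of $\wt\omega$ in segments, each end of which is on the left or the right side of the strip. Per period, let $A$ be the number of ends on the left and $B$ the number of segments with both ends on the left. Then $\iota(\omega,x)=A-2B$. The number $A$ is a sum of coordinates. By Lemma~\ref{lem:strip} a segment counted by $B$ crosses at most $\iota(\omega,\T)$ rungs, so there are $\poly(\zeta)$ possible routes for it. The segments following a given route are consecutive on each rung. We count them by following the ends of this interval from rung to rung, using additions and comparisons.
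\end{proof}

\subsection{Combing along an arc}

Let $\beta$ be an oriented arc starting at $v\in V$ and crossing $\T$ at the points $x_1,\dots,x_w$, in order. Fix a lift $\wt\beta$, starting at $\wt v$. The \emph{slit} at time $t$ is the initial segment of $\beta$ ending at $x_t$. The points $x_1,\dots,x_t$ divide the edges of $\T$ into $\zeta+t$ \emph{pieces}.

Each end of a lifted piece is an ideal vertex or lies on a lift of the slit. In the second case we extend the piece back along this lift to its initial ideal point. We call the result the \emph{extension} of the piece, and the geodesic with the same endpoints its \emph{straightening}.

\begin{definition}
The \emph{combing} of $\T$ along $\beta$ is the following sequence $\T=\T_0,\dots,\T_\kappa$, together with times $t_k$ and edge multiplicities $m_k$. Initially $t_0=0$ and $m_0\equiv1$. If $\beta$ is an edge of $\T_k$ then we stop. Otherwise $\beta$ starts in a triangle $D_k$ and first crosses the opposite side $e_k$. Let $H_k=m_k(e_k)$. In \emph{step} $k$ we add $H_k$ to the multiplicity of each of the other two sides of $D_k$, flip $e_k$, give the new edge multiplicity zero and set $t_{k+1}=t_k+H_k$.
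\end{definition}

\begin{lemma}\label{lem:comb}
The combing is well defined and finite. At time $t_k$ every piece straightens to an edge of $\T_k$, and $m_k(e)$ of them straighten to $e$. At each time in $(t_k,t_{k+1}]$ the slit cuts a piece straightening to $e_k$ into two pieces straightening to the other sides of $D_k$. At each time in $[t_k,t_{k+1})$, and for $k=\kappa$ at time $t_\kappa$, at most one edge of $\T_k$ has no piece.
\end{lemma}

\begin{proof}
If $e_k$ were identified with another side of $D_k$ then $D_k$ would be self-folded. Normalise so that $\wt D_k$ has vertices $0,1,\infty$, the deck group contains $z\mapsto z+1$, and $\wt\beta$ starts at $0$ and crosses $(1,\infty)$. Then $\wt\beta$ crosses its own translate, which is impossible. So $e_k$ can be flipped. Only the newest edge has multiplicity zero, and it is a side of $D_k$ at $v$. Hence $H_k>0$.

We now induct on time. Let $\wt D_k$ have vertices $\wt v,a,b$ and let $t_k\le t<t_{k+1}$. Some lifted piece $\Pi'$ still straightens to $ab$. As $\wt\beta$ crosses its extension but no lift of the slit, it crosses $\Pi'$ after time $t$. Let $\Pi$ be the next lifted piece that $\wt\beta$ crosses.

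Neither endpoint of the extension of $\Pi$ is $\wt v$. For otherwise the lifted edge containing $\Pi$ would meet $\wt\beta$ twice, or share an ideal point with it, or cross two lifts of $\beta$ starting at $\wt v$ and hence cross a translate of itself. So $\wt\beta$ crosses this extension exactly once. Since $\Pi$ comes no later than $\Pi'$, the endpoints of its extension lie in the closed interval from $a$ to $b$ that contains $\wt v$. Thus its straightening is an edge of $\wt\T_k$ which $\wt\beta$ crosses no later than $ab$, and so equals $ab$. The two new pieces straighten to $\wt va$ and $\wt vb$. The remaining statements follow, and the combing is finite as $t_k<t_{k+1}\le w$.
\end{proof}

\subsection{Runs}

The triangles $\wt D_k$ and $\wt D_{k+1}$ share exactly one side at $\wt v$. A \emph{run} is a maximal sequence of two or more consecutive steps whose triangles share the same side, which we call \emph{stationary}. The last step of one run is the first step of the next.

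\begin{lemma}\label{lem:runs}
There are $O(\zeta\log(w+\zeta))$ runs.
\end{lemma}

\begin{proof}
For $1\le k<\kappa$, let $\Phi_k$ be the sum of $\log m_k(e)$ over the edges other than the two sides of $D_k$ adjacent to the start of $\beta$. Then $0\le\Phi_k\le\zeta\log(w+\zeta)$. In passing to $\Phi_{k+1}$ we remove $e_k$ and insert a side of $D_k$ of multiplicity at least $H_k$. So $\Phi_k$ never decreases.

Let $A_i$ be the sum of the $H_j$ over the $i$th run, omitting its last step. Suppose that step $k$ ends the $i$th run and begins the next. Then the inserted edge is the old stationary side, which has multiplicity at least $A_i+H_k$, and $H_k\le A_{i+1}$. Hence
\[ \Phi_{k+1}-\Phi_k\ge\log(1+A_i/A_{i+1})\ge1+\tfrac12\log(A_i/A_{i+1}). \]
The last terms telescope and $1\le A_i\le w$, so the result follows.
\end{proof}

We call a run \emph{long} if it has at least $18\zeta$ steps.

\begin{lemma}\label{lem:spiral}
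Consider a long run with $\rho$ steps. There is a curve $\omega$, with deck transformation $g$ and $P=\iota(\omega,\T)$, and an interval of at least $P\rho/6\zeta$ times $t$ in the run, at each of which a new piece joins $\wt x_t$ to $g\wt x_{t-P}$. At these times $\wt\beta$ crosses rungs of the strip of $g$. The stationary side is a loop, and $\omega$ is the boundary curve of its neighbourhood that meets the initial segment of $\beta$.
\end{lemma}

We call this interval the \emph{spiral} of the run and $\omega$ its \emph{core}.

\begin{proof}
Let $\wt vb$ be the stationary side and let $\mathcal{B}$ be the union of $b$ and the lifts of the slit starting at $b$. At each time $t$ in the run a new piece joins $\wt x_t$ to a point $y_t\in\mathcal{B}$, and this piece is not cut again during the run. Say that $y_t$ has \emph{age} $s$ if it is a lift of $x_s$, and age zero if it is $b$. Its age is less than $t$.

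The pieces made at times $t$ and $t+1$ cobound a disc with parts of $\wt\beta$ and $\mathcal{B}$. A piece inside this disc would have both ends on $\mathcal{B}$, and so would not straighten to an edge. Hence $y_t$ moves around $\mathcal{B}$ in one direction, through consecutive ends of pieces. Its age therefore first decreases, then stays at zero and then increases, where any of these phases may be absent. It never passes the tip of a lift of the slit, as the tip advances just as fast. So in the third phase $y_t=g\wt x_{t-P}$ for fixed $g$ and $P>0$.

At a time $t_k$ the ends of the pieces form $2\zeta$ bundles, one for each end of each edge of $\T_k$. Later steps merge bundles but never split them. A step of the run in which every $y_t$ has age at most $t_k$ moves at least one of these bundles onto the stationary side, where it stays. So after time $t_k$ there are at most $2\zeta$ such steps. It follows that at most $2\zeta+1$ steps meet the first two phases, and that any $2\zeta+1$ consecutive steps of the third phase last longer than $P$. Thus the third phase lasts at least $(\rho/(2\zeta+1)-2)P\ge P\rho/6\zeta$.

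In this phase the edge crossed at time $t$ is the image under $g$ of the edge crossed at time $t-P$. So these edges are rungs of the strip of $g$, and $g$ is hyperbolic by Lemma~\ref{lem:strip}. The part of $\beta$ from $x_{t-P}$ to $x_t$, together with the new piece, is a simple closed curve $\omega$ representing $g$. The extension of this piece leaves $v$ on one side of the slit and returns on the other, which gives the last statement.
\end{proof}

\section{Subsurfaces}\label{sec:subsurfaces}

A \emph{subsurface} is a component of the complement of a multicurve, other than a pair of pants, where marked points count as boundary components. Its \emph{essential} curves are the non-peripheral ones. We will need a supply of simple curves near a graph.

\begin{lemma}\label{lem:spine}
Let $\Gamma\subset S-V$ be a connected graph with a chosen spanning tree. Consider the boundary curves of regular neighbourhoods of this tree together with one or two further edges. Each runs along each edge at most twice. A curve that crosses some loop in $\Gamma$ crosses one of these curves.
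\end{lemma}

\begin{proof}
Suppose that $x$ crosses none of them, and let $\pi_1(\Gamma)$ act on the tree dual to the lifts of $x$. Each generator is elliptic. For each pair $a,b$ of generators, one of $ab$, $ab^{-1}$ and $[a,b]$ is also elliptic, so their fixed sets meet. By Helly's property the group has a fixed point. Hence $x$ crosses no loop in $\Gamma$.
\end{proof}

\subsection{Projections}

We use the projections $\pi_Y$ of Masur and Minsky \cite[Section~2]{MM}. If $Y$ is a subsurface then $\pi_Y(x)$ is the set of components of $x\cap Y$, in the arc and curve graph of $Y$. If $Y=\omega$ is a curve then it is the set of lifts of $x$ that cross the core of the annular cover. We say that $x$ \emph{cuts} $Y$ if $\pi_Y(x)\neq\emptyset$, and write $d_Y(x,y)$ for the diameter of $\pi_Y(x)\cup\pi_Y(y)$. Two vertices meeting $n$ times are at distance $O(1+n)$. In particular $d_Y(\T,\T')=O(1)$ when $\T$ and $\T'$ differ by a flip.

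\begin{lemma}\label{lem:twist}
Suppose that $f\in\Mod(S)$ fixes a curve $\omega$ and that $x$ and $y$ cross $\omega$. Then $d_\omega(x,fx)=d_\omega(y,fy)+O(1)$. If $y$ has a finite orbit under $f$ then both are $O(1)$.
\end{lemma}

\begin{proof}
Up to $O(1)$, the algebraic intersection number $\tau$ of arcs in the annular cover is additive, is $f$--invariant and has absolute value $d_\omega$ \cite[Section~2.4]{MM}. So $\tau(x,fx)=\tau(y,fy)+O(1)$ and $\tau(y,f^jy)=j\,\tau(y,fy)+O(j)$.
\end{proof}

The next lemma is the usual counting argument for the lower bound in the distance formula; compare \cite{MM,ATW}. It also holds on closed surfaces.

\begin{lemma}\label{lem:count}
Let each of $\mu_0,\dots,\mu_L$ be a triangulation, or a filling set of curves which pairwise meet $O(1)$ times. Suppose that $D\ge1$ and $d_\omega(\mu_i,\mu_{i+1})\le D$ for all $i$ and all curves $\omega$. Then the sum of those $d_\omega(\mu_0,\mu_L)$ that exceed $CD$ is $O(\zeta DL)$.
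\end{lemma}

\begin{proof}
Behrstock's inequality, with Leininger's constants, says that if three curves $x,\omega,\omega'$ pairwise cross and $d_\omega(x,\omega')\ge10$ then $d_{\omega'}(x,\omega)\le4$ \cite{Behrstock,Mangahas}. By Lemma~\ref{lem:spine}, the curves that meet each edge of a triangulation at most twice fill $S$. So there is a universal $B$ such that
\[ \min\big(d_\omega(\mu_i,\omega'),\,d_{\omega'}(\mu_i,\omega)\big)\le B \]
whenever $\omega$ and $\omega'$ cross.

For each $\omega$ in the sum, let $I_\omega$ be the set of $i$ such that $d_\omega(\mu_0,\mu_i)$ and $d_\omega(\mu_i,\mu_L)$ both exceed $2B$. For $C$ large, $|I_\omega|\ge d_\omega(\mu_0,\mu_L)/2D$. Suppose that $\omega$ and $\omega'$ cross and $i\in I_\omega\cap I_{\omega'}$, say with $d_\omega(\mu_i,\omega')\le B$. Then $d_\omega(\mu_0,\omega')$ and $d_\omega(\mu_L,\omega')$ exceed $B$. Hence $d_{\omega'}(\mu_0,\mu_L)\le2B$, a contradiction. So each $i$ lies in at most $\zeta$ of the sets $I_\omega$.
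\end{proof}

\subsection{Annuli}

\begin{proposition}\label{prop:annuli}
Let $\omega$ be a curve. The core of a long run crosses $\beta$, and if $\omega$ crosses $\beta$ then:
\begin{enumerate}
\item the long runs with core $\omega$ have $O(\zeta\,d_\omega(\T,\beta))$ steps in total, and
\item if $d_\omega(\T,\beta)\ge C\zeta$ then some long run with core $\omega$ has at least $d_\omega(\T,\beta)-O(1)$ steps.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P=\iota(\omega,\T)$. For each lift of $\omega$, the times at which $\wt\beta$ crosses rungs of its strip form an interval. We call this a \emph{passage} if it contains more than $P$ times. By Lemma~\ref{lem:strip}, in a passage $\wt\beta$ crosses the lift. Every spiral with core $\omega$ lies in a passage, which gives the first statement. Whenever $\wt\beta$ crosses a lift of $\omega$, it crosses $(d_\omega(\T,\beta)+O(1))P$ rungs of its strip. Also by Lemma~\ref{lem:strip}, two passages share at most $P$ times, since distinct lifts of $\omega$ do not cross.

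Let $J$ be the first passage. Let $\wt\omega$ be its lift and let $g$ translate $\wt\omega$ in the direction of $\wt\beta$. We will use the fact that a lift of $\beta$ lying between two others, all three crossing $\wt\omega$, crosses every rung that the outer two both cross.

(1) A spiral with core $\omega$ lasts at least $3P$. So if it lay in a later passage, its last time $t$ would come after $J$. The piece made at time $t$ joins two consecutive translates of a lift of $\beta$ along a lift of $\omega$. A translate of the lift of $\beta$ given by $J$ lies between them and crosses this piece at a time in $J$, which is impossible. So all these spirals lie in $J$. A time lies in at most two runs, and (1) follows from Lemma~\ref{lem:spiral}.

(2) Let $t\in J$ be more than $P$ from both ends of $J$. Then $\wt x_t$ and $g\wt x_{t-P}$ lie on the same rung. A lift of $\beta$ passing between them crosses $\wt\omega$ and is not a translate of $\wt\beta$ by a power of $g$. It thus belongs to another passage, which has not begun by time $t$. Hence a piece joins $\wt x_t$ to $g\wt x_{t-P}$.

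Next we check that the combing lasts until $O(P)$ before the end of $J$. Suppose that $t_\kappa$ is more than $P$ before the end. Some edge of $\T_\kappa$ that has a piece crosses $\omega$. Lift the extension of this piece so that its endpoints are on opposite sides of $\wt\omega$. The only lifts of the slit that cross more than $P$ rungs of the strip are those in the $g^j\wt\beta$. These all start on the same side of $\wt\omega$, so the extension uses at most one of them. Therefore
\[ d_\omega(\T,\T_\kappa)\le|J\cap[0,t_\kappa]|/P+O(1). \]
As $\beta$ is an edge of $\T_\kappa$, only $O(P)$ times of $J$ come after $t_\kappa$.

By Lemma~\ref{lem:comb}, the geodesic from $\wt v$ to $g\wt v$ is therefore a side of $\wt D_k$ during all but $O(P)$ times of $J$. A step cuts only pieces that existed when it began, so each of these steps lasts at most $P$. This gives the required run.
\end{proof}

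\begin{corollary}\label{cor:length}
If $\beta$ is an edge of a triangulation joined to $\T$ by a path of length $L\ge1$, then the combing has at most $\poly(\zeta)L$ steps.
\end{corollary}

\begin{proof}
The coordinates of $\beta$ are computed in $\poly(\zeta)L$ operations, so $\log w\le\poly(\zeta)L$. By Lemma~\ref{lem:runs} there are at most $\poly(\zeta)L$ runs. A run has $O(\zeta)$ steps unless it is long and its core has $d_\omega(\T,\beta)$ above the threshold of Lemma~\ref{lem:count}. By that lemma and Proposition~\ref{prop:annuli}, the remaining runs have $O(\zeta^2L)$ steps in total.
\end{proof}

\subsection{Candidates}

\begin{definition}
A \emph{candidate graph} of $\T_k$ is made as follows.
\begin{enumerate}
\item Take the edges with $m_k(e)>\theta$, for some $\theta$.
\item If $k<\kappa$, add or remove any of the three sides of $D_k$.
\item Optionally, pull a block of consecutive ends of these edges off $v$ and join them at a new, unmarked vertex.
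\end{enumerate}
A \emph{candidate subsurface} is a regular neighbourhood of a component of a candidate graph, with any complementary discs and once-marked discs filled in. We discard those that are discs, annuli or pairs of pants. A \emph{candidate curve} is an essential boundary curve of a candidate subsurface, or of a neighbourhood of a single edge.
\end{definition}

There are $\poly(\zeta)$ candidates. They are short in $\T_k$ and can be listed once the multiplicities have been sorted.

\begin{proposition}\label{prop:large}
If $\beta$ cuts a subsurface $Y$ and $d_Y(\T,\beta)\ge C\zeta$, then $Y$ is a candidate subsurface of some $\T_k$.
\end{proposition}

\begin{proof}
Perturb $\partial Y$ so that it contains no $x_t$. Let $n$ be the number of arcs of $\T\cap Y$, so that $\T$ meets $\partial Y$ at most $2n$ times. Let $\beta_Y$ be the first component of $\beta\cap Y$, and let $t^*$ be the number of points $x_t$ that come before its end. Let $k$ be largest with $t_k\le t^*$. We work at time $t^*$ if $k<\kappa$, and at time $t_\kappa$ otherwise. In both cases the slit meets $Y$ in a possibly empty initial segment of $\beta_Y$. We assume that $Y$ is not a candidate of $\T_k$ and show that $d_Y(\T,\beta)=O(\zeta)$.

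Call an edge of $\T_k$ \emph{tall} if it has more than $2n$ pieces. By Lemma~\ref{lem:comb}, the set of tall edges arises from parts (1) and (2) of the definition. Each tall edge has a piece that misses $\partial Y$. Choose one, inside $Y$ if possible. Let $G$ be the union of the chosen pieces in $Y$ and the part of the slit in $Y$. If $v\notin Y$ then we omit from $G$ a small segment of the slit next to $\partial Y$.

If $v\notin Y$ then the chosen ends attached to the slit inside $Y$ form a block of consecutive ends at $v$, and we pull this block off. In either case, after collapsing the slit and ignoring isolated points, $G$ is a union of components of a candidate graph. As $Y$ is not a candidate, some essential curve of $Y$ misses $G$.

Enlarge $G$ by adding all the other pieces of tall edges that lie in $Y$. Two pieces in $Y$ with the same straightening cobound, with parts of the slit in $Y$, a disc containing at most one marked point. Such a disc lies in $Y$. So some essential curve of $Y$ still misses $G$.

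The \emph{scraps} are the components of the intersections of the remaining pieces with $Y$, together with the omitted segment of the slit. At most $2n\zeta$ scraps are whole pieces, and at most $2n$ others come from pieces that meet $\partial Y$. The scraps cut $Y-G$ into discs. Applying Lemma~\ref{lem:spine} to the dual graph gives an essential curve $\gamma$ of $Y$ that misses $G$ and meets each scrap at most twice. Thus $\gamma$ meets $\T$ at most $O(\zeta n)$ times, and so meets one of the $n$ arcs of $\T\cap Y$ at most $O(\zeta)$ times. Hence $d_Y(\T,\gamma)=O(\zeta)$.

At most one edge of $\T_k$ has no piece, so some edge $e$ that has a piece crosses $\gamma$. Let $\wt Y$ be a lift of $Y$. A lifted piece meets $\wt Y$ in a connected set, and a lift of the slit meets it in a terminal segment or not at all. So each lifted extension meets $\wt Y$ in a connected set. It follows that $\pi_Y(e)$ contains an arc $a$ made from part of one piece and at most two segments of the slit. This arc meets $\gamma$ at most $O(1)$ times.

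If $k<\kappa$ then the slit contains every point of $\beta_Y\cap\T$, so $a$ can be pushed off $\beta_Y$. If $k=\kappa$ then $e$ and $\beta$ are both edges of $\T_k$. In either case $d_Y(\gamma,\beta)=O(1)$, as required.
\end{proof}

\section{Determining reducibility}\label{sec:reducibility}

The system $\sigma(h)$ is an $h$--invariant multicurve, and the first return map of $h$ to each component of $S-\sigma(h)$ either has finite order or is pseudo-Anosov \cite{BLM}, \cite[Chapter~13]{FM}. We call the component \emph{periodic} or \emph{pseudo-Anosov} accordingly. No essential curve of a pseudo-Anosov component is periodic.

Let $Q=42\zeta^2$. A finite group acting on a hyperbolic surface has order at most $42|\chi|$. Hence each periodic curve has period at most $Q$, and on each periodic component some $h^r$ with $1\le r\le Q$ is the identity.

\begin{lemma}\label{lem:power}
Let $Y$ be a pseudo-Anosov component, or a curve of $\sigma(h)$ adjacent only to periodic components. For each $K\ge1$ there is an $N\le\poly(\zeta)K$ such that $h^N$ fixes $Y$ and $d_Y(x,h^Nx)\ge K$ for every $x$ that cuts $Y$.
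\end{lemma}

\begin{proof}
Gadre and Tsai showed that a pseudo-Anosov map of $Y$ has asymptotic translation length at least $1/O(\chi(Y)^2)$ on the curve graph \cite{GT}. For the once-holed torus and four-holed sphere this is classical. The arc and curve graph is uniformly quasi-isometric to the curve graph, and the first return time is at most $\zeta$. This proves the first case.

In the second case some $h^r$ with $r\le Q^2$ is the identity on both adjacent components. Let $y$ be a curve that crosses $Y$ and no other curve of $\sigma(h)$. Then $h^r$ acts on $y$ as a power of the Dehn twist about $Y$. This power is not zero, since $y$ is not periodic. So $d_Y(y,h^{rj}y)\ge j-O(1)$, and Lemma~\ref{lem:twist} completes the proof.
\end{proof}

\subsection{The canonical curve system}

\begin{theorem}\label{thm:canonical}
An additive machine can compute $\sigma(h)$ in $\poly(\zeta)\ell$ operations.
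\end{theorem}

\begin{proof}
Let $K_1$ be a large multiple of $\zeta$, and let $K$ be a large multiple of $K_1$. Let $N_0=\poly(\zeta)$ be the bound that Lemma~\ref{lem:power} gives for $K$.

In a \emph{sweep} we do the following for each edge $e$ of $\T$ and each $N\le N_0$. We compute the coordinates of $\beta=h^N(e)$ by following the given path $N$ times, comb $\T$ along $\beta$, and then undo the flips. By Corollary~\ref{cor:length} a sweep visits at most $\poly(\zeta)\ell$ triangulations.

Throughout, we keep the current coordinates of the arcs $h^j(e')$, for all edges $e'$ of $\T$ and $0\le j\le Q$. A curve is determined by its intersection numbers with the edges of $\T$. So a curve $\gamma$ is fixed by $h^j$ if and only if
\[ \iota(\gamma,e')=\iota(\gamma,h^j(e'))\quad\text{for every edge $e'$ of $\T$.} \]
By Lemma~\ref{lem:intersection} we can therefore decide whether a curve that is short in $\T_k$ is periodic, and find its period, in $\poly(\zeta)$ operations.

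In a first sweep we build a multicurve $M$, whose components we also keep in the current coordinates. Initially $M$ is empty. We add a candidate curve to $M$ whenever it is periodic, is not in $M$ and crosses no curve of $M$.

Each $c\in\sigma(h)$ either bounds a pseudo-Anosov component or is adjacent only to periodic ones. By Lemma~\ref{lem:power}, together with Proposition~\ref{prop:large} in the first case and Proposition~\ref{prop:annuli} in the second, $c$ occurs as a candidate curve. It crosses no periodic curve, so $\sigma(h)\subseteq M$.

For each candidate subsurface, Lemma~\ref{lem:spine} applied to a spine gives $\poly(\zeta)$ short, essential curves that fill it. In a second sweep we \emph{select} $c\in M$ if either:
\begin{enumerate}
\item[(a)] $c$ bounds a candidate subsurface whose filling curves are all non-periodic and disjoint from $M$, or
\item[(b)] $c$ is the core of a run with at least $K_1$ steps in the combing along $h^N(e)$, and $h^N(c)=c$.
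\end{enumerate}

Every curve of $\sigma(h)$ is selected. Indeed, a pseudo-Anosov component occurs as a candidate, and its essential curves are non-periodic and cross no periodic curve. So its boundary curves satisfy (a). The other curves of $\sigma(h)$ satisfy (b), by Lemma~\ref{lem:power} and Proposition~\ref{prop:annuli}(2).

Conversely, suppose that $c$ satisfies (a). As $\sigma(h)\subseteq M$, the candidate lies in one component of $S-\sigma(h)$. This component contains a non-periodic curve and so is pseudo-Anosov. Since $c$ is periodic it is peripheral in this component, and so $c\in\sigma(h)$.

Suppose instead that $c$ satisfies (b). Then $h^N(e)$ crosses $c$, and hence so does $e$. By Proposition~\ref{prop:annuli}(1) and the choice of $K_1$, the distance $d_c(e,h^N(e))$ exceeds the universal bound of Lemma~\ref{lem:twist}. So no periodic curve crosses $c$, and again $c\in\sigma(h)$.

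Each triangulation visited costs $\poly(\zeta)$ operations. At the end we are back at $\T$, with the coordinates of the selected curves in the registers.
\end{proof}

\subsection{Classes of finite order}

\begin{proposition}\label{prop:finite}
In $\poly(\zeta)\ell$ operations an additive machine can decide whether $h$ has finite order and, if so, find its order and decide whether it is reducible.
\end{proposition}

\begin{proof}
The class $h$ has finite order if and only if some $h^j$ with $1\le j\le Q$ fixes every edge of $\T$. Suppose that it does, and realise $h$ as an isometry. The edges generate $H_1(S,V)$ and a flip changes this generating set by an addition. So we can compute the Lefschetz numbers of the powers of $h$ on $S-V$, and the permutation of $V$. The Lefschetz number of $h^j$ is negative if $h^j$ is the identity, and otherwise it is the number of fixed points. This gives the order of $h$ and the number of orbits of each size. The Riemann--Hurwitz formula then gives the signature of the quotient orbifold. Finally, $h$ is irreducible if and only if this orbifold is a sphere with exactly three cone points and punctures in total \cite{Gilman}.
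\end{proof}

A class of infinite order is reducible if $\sigma(h)\neq\emptyset$ and is pseudo-Anosov otherwise. So these two results solve our problem when $V\ne\emptyset$.

\section{Closed surfaces}\label{sec:closed}

Now suppose that $V=\emptyset$. We will comb on a once-marked copy of $S$, but test curves on $S$ itself.

\subsection{Coordinates}

Let $\Sigma$ be $S$, with at most one marked point. A \emph{marking} $\Delta$ of $\Sigma$ consists of the \emph{cuffs} of a pants decomposition, a dual curve for each cuff, and the image of each dual curve under the twist about its cuff. A curve $x$ is determined by its \emph{$\Delta$--coordinates} $(\iota(x,\delta))_{\delta\in\Delta}$. These are related to its Dehn--Thurston coordinates by \emph{local formulae} \cite[Expos\'es 4 and 6]{FLP}, \cite{PH}. By this we mean rational piecewise-linear formulae in boundedly many variables, from a finite list that is independent of $\Sigma$. An additive machine evaluates these in $\poly(\zeta)$ operations. By homogeneity, it can replace division by a constant with multiplication of all the other registers, including its unit.

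A short pants decomposition of a triangulated surface can be found in polynomial time \cite{CHM}. So from any triangulation $\T'$ of $S$ we can construct a short marking $\Delta(\T')$, using only the labelled combinatorics of $\T'$. In particular $\Delta(h\T)=h\Delta(\T)$.

Given a marking, choose a hyperbolic metric on $\Sigma$ in which the cuffs are very short. Give each cuff $\alpha$ the collar whose boundary circles have length one, and let $\alpha^+$ be one of these circles. As the cuffs shrink, each pair of pants converges to the thrice-punctured sphere, which contains only six simple complete geodesics. So outside the collars, every arc of every simple closed geodesic lies close to one of six standard arcs in its pair of pants. Choose a point $p_\alpha\in\alpha^+$ away from all of these arcs.

\begin{lemma}\label{lem:closed}
Suppose that $\Delta$ and a curve $\gamma$ are short in a common triangulation of $\Sigma$. Then $\iota(x,\gamma)$ can be computed from the $\Delta$--coordinates of $x$ in $\poly(\zeta)$ operations.
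\end{lemma}

\begin{proof}
Mark all the points $p_\alpha$. Triangulate the resulting surface using the loops $\alpha^+$ and a standard pattern in each pair of pants. The geodesics $x$ and $\gamma$ miss the new marked points and are in minimal position, so their intersection number is unchanged. They are standard outside the collars and twist inside them, so their coordinates in this triangulation are given by local formulae. The controller finds the $\Delta$--coordinates of $\gamma$ by removing bigons. Now apply Lemma~\ref{lem:intersection}.
\end{proof}

In particular, we can pass from $\Delta(\T')$--coordinates to $\Delta(\T'')$--coordinates across a flip in $\poly(\zeta)$ operations.

\subsection{Lifting curves}

Let $\Delta=\Delta(\T)$ and give $S$ the metric above. Let $S^\bullet$ be $S$ marked at just one of the points $p_\alpha$, which we call $p$. Each simple closed geodesic $x$ of $S$ is also a curve $s(x)$ of $S^\bullet$. Extend the cuffs to a marking of $S^\bullet$ in a standard way. The coordinates of $s(x)$ in this marking are given by local formulae.

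Choose a triangulation $\T^\bullet$ of $S^\bullet$ in which this marking and $s(\Delta)$ are short. If $e'$ and $e''$ are the boundary curves of a neighbourhood of an edge $e$, then
\[ \iota(s(x),e)=\max\big(\iota(s(x),e'),\iota(s(x),e'')\big). \]
So Lemma~\ref{lem:closed} gives the coordinates of $s(x)$ in $\T^\bullet$.

Sliding the strand of $s(x)$ that is nearest to $p$ along some edge onto $p$ gives an arc $\beta(x)$, disjoint from $s(x)$. We find its coordinates by deleting the segments of this strand that turn about $p$. The arc $\beta(x)$ cuts everything that $s(x)$ cuts. Conversely, the edges crossed by a lift of $\beta(x)$ are all crossed by one lift of $s(x)$. So by Lemma~\ref{lem:strip} the core of a long run for $\beta(x)$ crosses $s(x)$.

\begin{lemma}\label{lem:lift}
Let $x$ be a curve of $S$.
\begin{enumerate}
\item If a curve $\omega$ crosses $x$ then $|d_{s(\omega)}(\T^\bullet,s(x))-d_\omega(\Delta,x)|\le\poly(\zeta)$.
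\item If a curve $\omega'$ of $S^\bullet$ crosses $s(x)$ and $d_{\omega'}(\T^\bullet,s(x))>\poly(\zeta)$, then $\omega'=s(\omega)$ for some curve $\omega$ that crosses $x$.
\item If $x$ cuts a proper subsurface $Y$ of $S$, then there is a subsurface $W$ of $S^\bullet$ which becomes $Y$ when $p$ is forgotten, and such that
\[ d_Y(\Delta,x)=O\big((d_W(\T^\bullet,s(x))+\poly(\zeta))^2\big). \]
\end{enumerate}
\end{lemma}

\begin{proof}
At the cost of an error of $\poly(\zeta)$ we may replace $\T^\bullet$ by $s(\Delta)$. We use the following observation. If lifts of two simple closed geodesics of $S$ cross the same two lifts of cuffs, then the region they enclose between these cuffs contains no lift of $p$. This holds because they follow the same standard arc in each pair of pants.

Suppose that $\omega$ crosses both $x$ and a cuff $\alpha$. Take lifts of $x$ and $\alpha$ that cross $\wt\omega$. Up to $O(1)$, the distance $d_\omega(\Delta,x)$ is the number $q$ of translates of $\wt\alpha$ along $\wt\omega$ that $\wt x$ crosses. By the observation, $x$ is parallel to $\omega$ in $S^\bullet$ between the first and last of these. So $d_{s(\omega)}(s(\Delta),s(x))\ge q-O(1)$.

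Conversely, suppose that $\omega'$ crosses $s(\alpha)$ and that $q=d_{\omega'}(s(\Delta),s(x))$ is large. Then a lift of $s(x)$ crosses $q-O(1)$ consecutive translates of a lift of $s(\alpha)$ along $\omega'$. As $x$ and $\alpha$ form no bigon in $S$, these translates remain distinct when $p$ is forgotten. So the image $\omega$ of $\omega'$ crosses $x$ and has $d_\omega(\Delta,x)\ge q-O(1)$. By the observation, $\omega'=s(\omega)$.

The remaining curves of $S^\bullet$ are the cuffs and the curves inside the pair of pants that contains $p$. For a cuff, both distances in (1) equal, up to $O(1)$, the number of crossings inside its collar between an arc of $x$ and an arc of the dual curve. For a curve inside that pair of pants the distance is $O(1)$, because the arcs of $s(x)$ and $s(\Delta)$ there come from a finite list. This proves (1) and (2).

Part (3) is immediate if $p\notin Y$. Otherwise let $Y^\bullet$ be $Y$ marked at $p$, and let $D\ge1$ bound $d_W(s(\Delta),s(x))$ for every $W$ that becomes $Y$. Surger components of $\Delta\cap Y$ and $x\cap Y$ to curves that are essential in $Y$. Join these by a geodesic in the curve graph of $Y^\bullet$, which has length $O(D)$.

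A vertex $u$ of this geodesic that is peripheral in $Y$ cuts off a once-marked annulus. The rest of $Y^\bullet$ is a subsurface $W$ that becomes $Y$. It contains both neighbours of $u$ and is cut by every vertex other than $u$. The bounded geodesic image theorem says that a geodesic whose vertices all cut $W$ has projection of universally bounded diameter \cite{MM,Webb}. Applying it on each side of $u$ shows that the neighbours of $u$ are $O(D)$ apart in $W$, and hence in $Y$. Forgetting $p$ therefore gives $d_Y(\Delta,x)=O(D^2)$.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given a path of length $\ell\ge2$ representing $h\in\Mod(S)$, decides whether $h$ is reducible, finds its Nielsen--Thurston type and computes $\sigma(h)$. It runs in time $\poly(\zeta)\,\ell\log^2\ell$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:simulate} it suffices to use $\poly(\zeta)\ell$ operations of an additive machine. When $V\ne\emptyset$ this is done by Theorem~\ref{thm:canonical} and Proposition~\ref{prop:finite}. When $V=\emptyset$ the proof of Proposition~\ref{prop:finite} applies with the curves of $\Delta$ in place of the edges in the test for finite order. We adapt the proof of Theorem~\ref{thm:canonical} as follows.

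A sweep now combs $\T^\bullet$ along $\beta(h^N\delta)$, for each $\delta\in\Delta$ and $N\le N_0$. We compute $h^N\delta$ by following the given path, using Lemma~\ref{lem:closed}. Each $\T_k$ is also a triangulation of $S$. We keep the $\Delta(\T_k)$--coordinates of $M$ and of the curves $h^j\delta'$, for $\delta'\in\Delta$ and $0\le j\le Q$. We forget $p$ in every candidate and every core before testing it, and before choosing filling curves. All tests then take place in $S$ and use Lemma~\ref{lem:closed}.

Each combing still has at most $\poly(\zeta)\ell$ steps. Indeed, Lemma~\ref{lem:runs} bounds the number of runs as before. By Proposition~\ref{prop:annuli} and Lemma~\ref{lem:lift}(1) and (2), a run with more than $\poly(\zeta)$ steps has core $s(\omega)$ with $d_\omega(\Delta,h^N\Delta)$ large. The runs with this core have $O(\zeta\,d_\omega(\Delta,h^N\Delta))$ steps in total. Now apply Lemma~\ref{lem:count}, with $D=\poly(\zeta)$, to the markings along the path from $\T$ to $h^N\T$.

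Finally, take $K_1$ and then $K$ to be sufficiently large polynomials in $\zeta$. By Lemma~\ref{lem:lift}(3) and Proposition~\ref{prop:large}, each proper pseudo-Anosov component is the image of a candidate subsurface. By Lemma~\ref{lem:lift}(1) and Proposition~\ref{prop:annuli}, each curve of $\sigma(h)$ adjacent only to periodic components satisfies (b). If $c$ satisfies (b) then Lemma~\ref{lem:lift}(1) and (2) show that $\delta$ crosses $c$ and that $d_c(\delta,h^N\delta)$ is large, so $c\in\sigma(h)$. The argument for (a) is unchanged. The output is the $\Delta$--coordinates of the curves of $\sigma(h)$.
\end{proof}

Since Proposition~\ref{prop:finite} also recognises the identity, we obtain:

\begin{corollary}\label{cor:words}
For a fixed surface and a fixed finite generating set, the reducibility problem and the word problem for $\Mod(S)$ can be solved in time $O(\ell\log^2\ell)$, where $\ell$ is the word length. \qed
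\end{corollary}

\begin{remark}
Disconnected surfaces are allowed in \cite{Bell}. For these we apply Theorem~\ref{thm:main} to the first return map of $h$ to each component, which is given by a path of length at most $\zeta\ell$. The class $h$ is reducible if and only if one of these maps is, and $\sigma(h)$ is the union of their canonical curve systems.
\end{remark}

\begin{remark}\label{rem:limits}
When $h$ is reducible and has finite order, we detect this without producing an invariant multicurve. We also leave open whether reducibility can be decided in linear time. Computing $\sigma(h)$ faster would need progress in arithmetic. On the once-marked torus, the canonical curve of the conjugate of a Dehn twist by a word gives, up to sign, a column of the corresponding product of elementary matrices. We know of no way to compute such a column in $o(\ell\log^2\ell)$ bit operations.
\end{remark}

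\begin{thebibliography}{99}
\bibitem{AHT} I.~Agol, J.~Hass and W.~Thurston. The computational complexity of knot genus and spanning area. \emph{Trans. Amer. Math. Soc.} 358 (2006).
\bibitem{ATW} T.~Aougab, S.~Taylor and R.~Webb. Effective Masur--Minsky distance formulas and applications to hyperbolic 3-manifolds. Preprint.
\bibitem{Baroni} F.~Baroni. Uniformly polynomial-time classification of surface homeomorphisms. arXiv:2402.00231.
\bibitem{Behrstock} J.~Behrstock. Asymptotic geometry of the mapping class group and Teichm\"uller space. \emph{Geom. Topol.} 10 (2006).
\bibitem{Bell} M.~Bell. Deciding reducibility of mapping classes is in $\mathbf{NP}$. arXiv:1403.2997.
\bibitem{BS} M.~Bell and S.~Schleimer. The word problem for the mapping class group in quasi-linear time. arXiv:2511.02459.
\bibitem{BW} M.~Bell and R.~Webb. Polynomial-time algorithms for the curve graph. arXiv:1609.09392.
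\bibitem{BLM} J.~Birman, A.~Lubotzky and J.~McCarthy. Abelian and solvable subgroups of the mapping class group. \emph{Duke Math. J.} 50 (1983).
\bibitem{Calvez} M.~Calvez. Fast Nielsen--Thurston classification of braids. arXiv:1112.0165.
\bibitem{CHM} \'E.~Colin de Verdi\`ere, A.~Hubard and A.~de Mesmay. Discrete systolic inequalities and decompositions of triangulated surfaces. arXiv:1408.4036.
\bibitem{EN} J.~Erickson and A.~Nayyeri. Tracing compressed curves in triangulated surfaces. \emph{Discrete Comput. Geom.} 49 (2013).
\bibitem{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.
\bibitem{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru. \emph{Thurston's work on surfaces}. Princeton University Press, 2012.
\bibitem{FT} A.~Frank and \'E.~Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. \emph{Combinatorica} 7 (1987).
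\bibitem{GT} V.~Gadre and C.-Y.~Tsai. Minimal pseudo-Anosov translation lengths on the complex of curves. \emph{Geom. Topol.} 15 (2011).
\bibitem{Gilman} J.~Gilman. Structures of elliptic irreducible subgroups of the modular group. \emph{Proc. London Math. Soc.} 47 (1983).
\bibitem{HH} D.~Harvey and J.~van der Hoeven. Integer multiplication in time $O(n\log n)$. \emph{Ann. of Math.} 193 (2021).
\bibitem{Hatcher} A.~Hatcher. On triangulations of surfaces. \emph{Topology Appl.} 40 (1991).
\bibitem{KM} T.~Koberda and J.~Mangahas. An effective algebraic detection of the Nielsen--Thurston classification of mapping classes. arXiv:1312.6141.
\bibitem{Mangahas} J.~Mangahas. Uniform uniform exponential growth of subgroups of the mapping class group. \emph{Geom. Funct. Anal.} 19 (2010).
\bibitem{MSTY} D.~Margalit, B.~Strenner, S.~Taylor and S.~\"O.~Yurtta\c{s}. Quadratic-time computations for pseudo-Anosov mapping classes. arXiv:2408.07596.
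\bibitem{MM} H.~Masur and Y.~Minsky. Geometry of the complex of curves II: Hierarchical structure. \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem{Mosher} L.~Mosher. Mapping class groups are automatic. \emph{Ann. of Math.} 142 (1995).
\bibitem{PH} R.~Penner and J.~Harer. \emph{Combinatorics of train tracks}. Princeton University Press, 1992.
\bibitem{Schonhage} A.~Sch\"onhage. Schnelle Berechnung von Kettenbruchentwicklungen. \emph{Acta Inform.} 1 (1971).
\bibitem{Webb} R.~Webb. A short proof of the bounded geodesic image theorem. arXiv:1301.6187.
\end{thebibliography}

\end{document}
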